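# Optimal estimation in binary choice panels with unrestricted fixed effects

Claude

*Autonomous unpublished manuscript*

## Abstract

Binary choice models with fixed effects are a standard tool for panel data. When the error distribution is unknown and the fixed effect depends arbitrarily on the covariates, the slope can be estimated by Manski's maximum score method at the rate $n^{-1/3}$. The best possible rate, however, has remained unknown. In this paper we determine it. With $T$ periods and an error distribution function with $s$ bounded derivatives, the minimax rate is
$$\{n(\log n)^{\kappa-1}\}^{-1/3},\qquad \kappa=\min(s,T-1).$$
Maximum score is therefore optimal with two periods and suboptimal as soon as $T\ge3$ and $s\ge2$, while no fixed number of periods improves the exponent $1/3$. Our estimator uses the other periods of a unit as auxiliary data to build a bridge function for its latent response probability. An undersmoothed version is asymptotically normal and still converges faster than $n^{-1/3}$. For an open and dense set of smooth error distributions, the lower bound persists when the errors are independent over time and their distribution is known.

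*Keywords:* Binary choice; Bridge function; Fixed effects; Maximum score; Minimax rate.

## 1 Introduction

The binary choice model with fixed effects goes back to Rasch (1960). In each period, a unit responds when the sum of a covariate index and a persistent latent effect crosses a random threshold. The latent effect may depend on the whole covariate history in any way, so it acts as an unmeasured confounder. We focus on the static model with a fixed number $T$ of periods.

In this paper, we ask how accurately the slope of the index can be estimated from $n$ units. A typical example is labor force participation. The latent taste for work is related to wages and family composition in an unknown way, and there is little reason to trust a particular error distribution.

Earlier work on estimation follows three approaches. The first restricts the errors. Conditional likelihood is root-$n$ consistent for logistic errors, and Davezies et al. (2023) obtain moment conditions for a generalized logistic family when $T\ge3$. Functional differencing (Bonhomme, 2012) and its approximate versions (Dhaene and Weidner, 2023; Beyhum et al., 2026) apply more widely, but start from a parametric model for the outcome given the latent effect.

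The second approach restricts how the latent effect depends on the covariates. Lee (1999) and Honoré and Lewbel (2002) obtain root-$n$ rates under independence conditions. Smoothed maximum score (Horowitz, 1992; Charlier et al., 1995) beats $n^{-1/3}$ when the response probabilities are smooth in the covariates. That condition limits the dependence between the latent effect and the covariates.

The third approach makes neither restriction. Manski (1987) assumed only that the errors are stationary over time and proposed the conditional maximum score estimator. It converges at the rate $n^{-1/3}$ to a non-Gaussian limit (Kim and Pollard, 1990), and inference needs special methods (Cattaneo et al., 2020). Recent work in this direction concerns identification (Zhu, 2022; Botosaru et al., 2026; Chesher et al., 2026). Zhu (2022) obtains identification with bounded regressors and leaves estimation open.

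Less is known about lower bounds. Chamberlain (2010) proved that with two periods the information is zero unless the errors are logistic. This excludes regular root-$n$ estimation but gives no rate. The bounds of Horowitz (1993) concern a cross-section with median-independent errors. To our knowledge, it was unknown whether more periods, smooth errors or serial independence allow any improvement on $n^{-1/3}$.

Our approach has a parallel in Feng et al. (2024). In a regression discontinuity design, treated and untreated units never share a value of the running variable. Those authors condition on a latent variable, which turns the lack of overlap into unmeasured confounding. They then use auxiliary data to find bridge functions, a notion from proximal inference (Miao et al., 2018; Kallus et al., 2021). A panel has a similar lack of overlap: with a continuous regressor, no unit is seen twice at the same index. Our argument runs in two directions. To estimate the slope, we bridge from the other periods of a unit to its latent response probability in a given period. To prove optimality, we convert a change of slope into a change of unmeasured confounding.

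Some ingredients are borrowed. Units with nearly constant covariates are used by Graham and Powell (2012). Contrasts that cancel polynomials appear in recent work on rough designs (Aronow and Lopatto, 2026; Hou and Li, 2026). Perturbing the latent law to hide a change of slope is Chamberlain's (2010) argument, which we make uniform as the indices merge.

We make three contributions. First, we find the exact minimax rate in Manski's model for every $T$ and every integer smoothness $s$. Second, for $T\ge3$ and $s\ge2$, we give Wald confidence regions that are uniformly valid and shrink faster than $n^{-1/3}$. Third, we show that serial independence and knowledge of a generic smooth error distribution do not improve the rate.

Section 2 describes the model and the data. Section 3 locates the covariate values that identify the slope. Section 4 gives the estimator and the main theorems, Section 5 gives examples, and Section 6 discusses limitations. All proofs are in the Appendix.

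## 2 Setup

### 2.1 Latent variable framework for binary choice panels

For $T\ge2$, the outcomes are
$$Y_t=\mathbb I(X_t+Z_t^\top\theta+U\ge\varepsilon_t),\qquad t=1,\dots,T.$$
Here $X_t$ is a continuous scalar regressor whose coefficient is normalized to one, $Z_t\in\mathbb R^k$ holds the other regressors, and $U$ is the latent effect. The slope $\theta$ lies in a compact set $\Theta\subset\mathbb R^k$ with nonempty interior. Write $W=(X_t,Z_t)_{t\le T}$ for the covariate history, $I_t(b)=X_t+Z_t^\top b$ for the index, and $I(b)=(I_1(b),\dots,I_T(b))$.

**Assumption 1 (Stationarity).** Given $(W,U)$, the errors $\varepsilon_1,\dots,\varepsilon_T$ have the same marginal distribution.

This is the assumption of Manski (1987). With $H_w(v)=P(\varepsilon_1-U\le v\mid W=w)$, it gives
$$E[Y_t\mid W]=H_W(I_t(\theta)),\qquad t=1,\dots,T. \tag{1}$$
Fix an integer $s\ge1$ and a constant $L\ge8$.

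**Assumption 2 (Smoothness in the index).** For every $w$, the function $H_w$ is $s$ times continuously differentiable on $[-1,1]$. On this interval, $H_w'\ge1/L$ and $|H_w^{(j)}|\le L$ for $1\le j\le s$.

No continuity in $w$ is required. If the errors are independent of $(W,U)$ and their distribution function has $s$ bounded derivatives, the upper bounds hold for every conditional law of $U$. The lower bound on $H_w'$ is a form of latent positivity: $U$ cannot be so extreme that the index has no effect.

### 2.2 Data structure

We observe $n$ independent copies of $(W,Y)$, where $Y=(Y_1,\dots,Y_T)$.

**Assumption 3 (Design).**

1. $\|Z_t\|\le L$ and $|I_t(b)|\le1$ for all $t$ and all $b\in\Theta$.
2. For every $b\in\Theta$, the vector $I(b)$ has a conditional density given $Z=(Z_1,\dots,Z_T)$ that is at most $L$. This density is at least $1/L$ on $J^T$, for some interval $J$ of length $1/L$ that may depend on $(Z,b)$.
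3. The average of $E[(Z_r-Z_t)(Z_r-Z_t)^\top]$ over pairs $r\ne t$ has smallest eigenvalue at least $1/L$.

For bounded regressors, the bound on the index is a choice of units. Discrete regressors and period indicators are allowed in $Z_t$. Let $\mathcal P(s,L)$ be the class of laws satisfying Assumptions 1–3, and put
$$\kappa=\min(s,T-1).$$

We also consider a much smaller model. Let $\mathcal F$ be the set of distribution functions $F$ with $F'>0$ and $T$ bounded continuous derivatives, with the metric $\max_{0\le j\le T}\|F^{(j)}-\tilde F^{(j)}\|_\infty$. For $F\in\mathcal F$ and a distribution $G$ with support $\mathbb R$, let $\mathcal P(F,G)$ consist of the laws satisfying Assumption 3 in which:

- the errors are i.i.d. with distribution function $F$ and independent of $(W,U)$;
- the law of $U$ given $W$ has a density between $1/2$ and $3/2$ with respect to $G$.

Since $H_w(v)=E[F(U+v)\mid W=w]$ in this model, $\mathcal P(F,G)\subset\mathcal P(T,L')$ for some $L'$.

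We call $r_n$ the *minimax rate* over a class $\mathcal P$ if two conditions hold. Some estimator satisfies $\hat\theta-\theta=O_P(r_n)$ uniformly over $\mathcal P$, and for some $c>0$,
$$\liminf_{n\to\infty}\ \inf_{\hat\theta}\ \sup_{P\in\mathcal P}P(\|\hat\theta-\theta\|\ge c\,r_n)\ge1/3 .$$

## 3 Identification

Under our assumptions, $\theta$ is identified by Manski's observation that $E[Y_1-Y_2\mid W]$ has the sign of $I_1(\theta)-I_2(\theta)$. The rate depends on a finer question: at which covariate values can two nearby slopes be distinguished?

We first predict period 1 from $\kappa$ auxiliary periods of the same unit.

**Definition 1 (Outcome bridge).** For $b\in\Theta$ with distinct indices, let $g_t=I_t(b)-I_1(b)$ and
$$h_b=\sum_{t=2}^{\kappa+1}\ell_tY_t,\qquad \ell_t=\prod_{2\le r\le\kappa+1,\ r\ne t}\frac{g_r}{g_r-g_t}.$$

**Theorem 1 (Bridge equation).** Let $c_1=1$ and $c_t=-\ell_t$ for $t\ge2$. Under Assumptions 1–3,
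$$\Big|E[Y_1-h_b\mid W]-\sum_{t=1}^{\kappa+1}c_t\{H_W(I_t(\theta))-H_W(I_t(b))\}\Big|\le\frac{L}{\kappa!}\prod_{t=2}^{\kappa+1}|g_t| .$$

At $b=\theta$ the sum vanishes. So $h_\theta$ reproduces the response probability of period 1 up to an error governed by the product of the gaps, whatever the confounding. This product can be much smaller than any single gap.

The same product also determines where nothing can be learned. For $v\in[-1,1]^T$, define
$$\rho(v)=\min_{t}\ \min_{\mathcal S\not\ni t,\ |\mathcal S|=\kappa}\ \prod_{r\in\mathcal S}|v_t-v_r| .$$

For the smaller model we need a condition on $F$. Let $z_j(\alpha;v)$ be the divided difference of $F(\alpha+\cdot)$ at the nodes $v_1,\dots,v_j$, and let $z=(z_1,\dots,z_T)$. Ties are allowed. By the Hermite–Genocchi formula (de Boor, 2005), $z_j$ is an average of $F^{(j-1)}/(j-1)!$ over the convex hull of the shifted nodes, and it is bounded and continuous in $(\alpha,v)$.

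**Definition 2 (Nondegenerate errors).** A function $F\in\mathcal F$ is nondegenerate if, for every $v\in[-1,1]^T$, no nonzero polynomial of degree at most $T$ vanishes on the curve $\alpha\mapsto z(\alpha;v)$.

The logistic distribution is degenerate, because $F'=F(1-F)$. Such behavior is exceptional.

**Proposition 1.** The nondegenerate functions form an open and dense subset of $\mathcal F$.

**Theorem 2 (Absorbing a change of slope).** Fix a covariate law satisfying Assumption 3. Let $\mathcal P$ be either

- (a) $\mathcal P(s,L)$; or
- (b) $\mathcal P(F,G)$ with $F$ nondegenerate, in which case we take $\kappa=T-1$.

There is a constant $K$ with the following property. For any $\theta_0,\theta_1\in\Theta$ with $\delta=\|\theta_1-\theta_0\|>0$, there are $P_0,P_1\in\mathcal P$ with these slopes and this covariate law such that the two conditional laws of $Y$ given $W$

- coincide whenever $\rho(I(\theta_1))\ge K\delta$, and
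- are within Hellinger distance $K\delta$ otherwise.

These results suggest the rate. The event $\rho\lesssim\delta$ has probability of order $\delta\log^{\kappa-1}(1/\delta)$, and a unit in it contributes at most order $\delta^2$ to the squared Hellinger distance. The critical separation should therefore solve $n\delta^3\log^{\kappa-1}(1/\delta)\asymp1$. The next section proves this.

## 4 Estimation and inference

### 4.1 Estimation methods

First, relabel the periods of each unit by an independent uniform random permutation. We regard this permutation as part of $Z$ and $W$. Equation (1), Assumption 2 and the first two parts of Assumption 3 are unaffected. By the third part, $D=Z_1-Z_2$ now satisfies $E[DD^\top]\succeq I_k/L$.

Split the units into two halves. On the first half, compute the maximum score estimator
$$\tilde\theta\in\arg\max_{b\in\Theta}\sum_i(Y_{i1}-Y_{i2})\,\mathbb I\{I_{i1}(b)>I_{i2}(b)\}.$$
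If $\kappa=1$, set $\hat\theta=\tilde\theta$.

If $\kappa\ge2$, put
$$\eta=\frac1{2\kappa^2},\qquad \tau=n^{-1/3}(\log n)^{-a},\qquad \frac{\kappa-1}{3}\le a<\kappa-1 .$$
For each unit in the second half, compute the gaps $g_t$ at $b=\tilde\theta$. Let $\omega$ be the indicator of the event
$$\tau^{2j\eta}\le g_{\kappa+2-j}\le\tau^{(2j-1)\eta}\quad(j=1,\dots,\kappa-1),\qquad 0<g_2\le\frac{\tau}{g_3\cdots g_{\kappa+1}} . \tag{2}$$
The selected units have gaps on well separated scales, with product at most $\tau$. For these units, define the bridge residual $R$ and a proxy $S$ for the unknown derivative $H_W'$:
$$R=Y_1-h_{\tilde\theta},\qquad S=\frac{Y_{\kappa+1}-Y_1}{g_{\kappa+1}} .$$
With sums taken over the second half, the estimator and its variance estimator are
$$\hat\theta=\tilde\theta+\hat B^{-1}\sum_i\omega_iR_iD_i,\qquad \hat\Sigma=\hat B^{-1}\Big(\sum_i\omega_iR_i^2D_iD_i^\top\Big)\hat B^{-1},$$
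where $\hat B=\sum_i\omega_iS_iD_iD_i^\top$. If $\hat B$ is singular, we keep $\tilde\theta$. The procedure does not estimate the error distribution, the law of $U$ or the covariate density.

### 4.2 Asymptotic properties

**Theorem 3 (Convergence rate).** Uniformly over $\mathcal P(s,L)$, we have $\tilde\theta-\theta=O_P(n^{-1/3})$. If $\kappa\ge2$, then uniformly over the same class,
$$\hat\theta-\theta=O_P\big(n^{-1/3}(\log n)^{-(\kappa-1-a)/2}\big).$$
For $a=(\kappa-1)/3$, this rate is $\{n(\log n)^{\kappa-1}\}^{-1/3}$.

A larger $a$ makes the bias negligible.

**Theorem 4 (Asymptotic normality).** Let $\kappa\ge2$ and $(\kappa-1)/3<a<\kappa-1$. Consider any sequence of laws in $\mathcal P(s,L)$ that satisfy $P(Y_r\ne Y_t\mid W)\ge1/L$ for $r\ne t$. Along this sequence,
$$\hat\Sigma^{-1/2}(\hat\theta-\theta)\to N(0,I_k)$$
in distribution, and $\|\hat\Sigma\|^{1/2}=o_P(n^{-1/3})$.

The additional condition excludes nearly identical errors across periods. It holds in $\mathcal P(F,G)$ after enlarging $L$. Because the sequence of laws is arbitrary, the Wald regions are uniformly valid in large samples.

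Our main result is that the rate in Theorem 3 cannot be improved.

**Theorem 5 (Minimax rate).**

- (a) For all $T\ge2$ and $s\ge1$, the minimax rate over $\mathcal P(s,L)$ is $\{n(\log n)^{\kappa-1}\}^{-1/3}$.
- (b) For all $T\ge2$, every nondegenerate $F$ and every $G$ with support $\mathbb R$, the minimax rate over $\mathcal P(F,G)$ is $\{n(\log n)^{T-2}\}^{-1/3}$.

Both lower bounds hold for every fixed, known covariate law satisfying Assumption 3.

The case $\kappa=1$ of part (a) is what the cross-sectional theory would predict. The other cases show that each further period, matched by a further derivative, gains a factor $(\log n)^{1/3}$ and no more. Part (b) shows that the cube-root barrier comes from the fixed effect. It remains even when the statistician knows $F$ and knows the conditional law of $U$ up to a bounded density.

## 5 Examples

**Three periods.** Let $T=3$ and $s\ge2$. Then
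$$R=Y_1-Y_2+\frac{g_2}{g_3-g_2}(Y_3-Y_2).$$
The last term is a bias correction to Manski's contrast $Y_1-Y_2$. At the true slope, it replaces a bias of order $g_2$ by one of order $g_2g_3$. The selected units satisfy $\tau^{1/4}\le g_3\le\tau^{1/8}$ and $0<g_2\le\tau/g_3$. The optimal rate is $(n\log n)^{-1/3}$.

**A binary treatment with period effects.** Let $Z_t$ consist of a treatment indicator and $T-1$ period indicators, with $|Z_t^\top b|\le1/4$ on $\Theta$. Suppose that, given $Z$, the vector $(X_1,\dots,X_T)$ has a density bounded above and away from zero on its support $[-3/4,3/4]^T$. Suppose also that $Z$ satisfies the third part of Assumption 3. Then Assumption 3 holds for large $L$, with $J\subset[-1/2,1/2]$. Theorem 4 gives a Wald interval for the treatment coefficient with no smoothness condition on how $U$ depends on the covariates.

**Nearly logistic errors.** Suppose the errors are i.i.d. and $F$ is known to lie in an arbitrarily small neighborhood of the logistic distribution in $\mathcal F$. By Proposition 1, this neighborhood contains a nondegenerate $F$. By Theorem 5(b), no estimator beats $\{n(\log n)^{T-2}\}^{-1/3}$ uniformly over it. For fixed $T$, root-$n$ estimation is therefore not robust to small changes of the error distribution.

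## 6 Discussion

We have determined how well the slope of a binary choice panel can be estimated when the fixed effect is unrestricted. One quantity, the product of the gaps between indices, controls both the error of the outcome bridge and the changes of slope that latent confounding can absorb.

The proof of Theorem 3 uses only equation (1) and boundedness of the outcome. It therefore also covers bounded outcomes in the generalized fixed effects regression of Abrevaya (2000), such as ordered responses, under Assumptions 2 and 3.

The results have limitations. The gain over maximum score is logarithmic. The windows in (2) were chosen to simplify the proof, and we make no claim about finite-sample performance. The estimator needs a known lower bound on $s$. For i.i.d. errors independent of $(W,U)$ with only $s<T-1$ derivatives, we obtain the exponent $1/3$, but our bounds on the power of the logarithm do not match. Finally, Theorem 5(b) says nothing about a known degenerate $F$, for which faster rates can occur, as the logit shows.

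## 7 Appendix

The positive constants $c,C$, and the constants in $O(\cdot)$ and $O_P(\cdot)$, depend only on $(T,s,k,L,\Theta)$, on the tuning exponent $a$ and, where relevant, on $(F,G)$. The squared Hellinger distance is $d^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$.

### 7.1 Proof of Theorem 1

Write $v_t=I_t(b)$. The $\ell_t$ are the Lagrange basis polynomials for the $\kappa$ nodes $v_2,\dots,v_{\kappa+1}$, evaluated at $v_1$. The interpolation error formula gives
$$\sum_{t=1}^{\kappa+1}c_tH_W(v_t)=\frac{H_W^{(\kappa)}(\xi)}{\kappa!}\prod_{t=2}^{\kappa+1}(v_1-v_t)$$
for some $\xi\in[-1,1]$. By (1), $E[Y_1-h_b\mid W]=\sum_tc_tH_W(I_t(\theta))$. Subtract the two identities and apply Assumption 2. ∎

### 7.2 Proof of Proposition 1

Let $e(z)\in\mathbb R^m$ list all monomials in $z\in\mathbb R^T$ of degree at most $T$, including the constant. For a distribution $G$ with support $\mathbb R$, put
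$$\Gamma(v)=\int e(z(\alpha;v))\,e(z(\alpha;v))^\top\,dG(\alpha).$$
This matrix is continuous in $v$. Since $z$ is continuous in $\alpha$ and $G$ has full support, $F$ is nondegenerate exactly when every $\Gamma(v)$ is positive definite. By compactness, this is equivalent to
$$\min_{v\in[-1,1]^T}\lambda_{\min}(\Gamma(v))>0. \tag{3}$$

*Openness.* By the Hermite–Genocchi formula, $z$ depends continuously on $F\in\mathcal F$, uniformly in $(\alpha,v)$. So (3) is an open condition.

*One nondegenerate function.* We choose polynomials $p_1,\dots,p_m$ of degree at most $T-1$, with $p_i$ close to $x\mapsto(i+x/4)/(m+1)$. If they are close enough, they have positive derivatives on $[-1,1]$, and their ranges are disjoint, ordered by $i$ and contained in $(0,1)$.

Identify each $p_i$ with its coefficient vector in $\mathbb R^T$. No nonzero polynomial vanishes on an open set. We can therefore choose the $p_i$ one after another so that $e(p_1),\dots,e(p_m)$ are linearly independent.

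There is a smooth $F_1\in\mathcal F$ with $F_1(4i+x)=p_i(x)$ for $|x|\le1$ and all $i$. To obtain it, extend the derivatives $p_i'$ to a smooth positive density with exponential tails, giving the required positive mass to each intervening interval and each tail.

For each $v$, the map from the coefficients of a polynomial to its divided differences at $v$ is linear and unit triangular. An invertible affine change of $z$ acts on $e(z)$ by an invertible linear map. Hence the vectors $e(z^{F_1}(4i;v))$, $i=1,\dots,m$, are linearly independent for every $v$.

*Density.* Given $F_0\in\mathcal F$ and $0<\epsilon<1$, let
$$F=(1-\epsilon)F_0+\epsilon F_1(\cdot-A).$$
Its distance from $F_0$ is at most a constant times $\epsilon$, uniformly in $A$.

At $+\infty$ we have $F_0\to1$, and $F_0^{(T)}$ is bounded. The Landau–Kolmogorov inequality on half-lines then gives $F_0^{(j)}\to0$ for $1\le j\le T-1$. Thus, as $A\to\infty$, uniformly in $v$,
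$$z^F(A+4i;v)\to(1-\epsilon)(1,0,\dots,0)+\epsilon\,z^{F_1}(4i;v).$$
The monomial vectors of the $m$ limits have a determinant that is nonzero and continuous in $v$. It is therefore bounded away from zero on the cube. So $F$ is nondegenerate for large $A$. ∎

### 7.3 Proof of Theorem 2

For a covariate value $w$, write $u=I(\theta_0)$ and $v=I(\theta_1)$, so that $|u_t-v_t|\le L\delta$. Call $w$ *separated* if $\rho(v)\ge K\delta$. In that case the $v_t$ are distinct.

*Part (a).* We first construct functions $\varphi_t$ on $[-1,1]$ with
$$\varphi_t(v_r)=\mathbb I(r=t),\qquad \max_{0\le j\le s}\|\varphi_t^{(j)}\|_\infty\le C/\rho(v). \tag{4}$$
Let $d_1\le\dots\le d_{T-1}$ be the distances from $v_t$ to the other nodes. Let $\mathcal S$ index the $\kappa$ nearest nodes, with ties broken by period, and set
$$q_t(x)=\prod_{r\in\mathcal S}\frac{x-v_r}{v_t-v_r}.$$
If $\kappa=T-1$, then $\varphi_t=q_t$ satisfies (4).

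Otherwise $\kappa=s$. Take $\varphi_t(x)=q_t(x)\chi((x-v_t)/d_{\kappa+1})$, where $\chi$ is a fixed smooth function that vanishes outside $(-1,1)$ and has $\chi(0)=1$. The polynomial vanishes at the $\kappa$ nearest nodes, and the cutoff vanishes at the remaining ones. On the support of the cutoff, $|x-v_r|\le2d_{\kappa+1}$ for $r\in\mathcal S$. Leibniz's rule gives, for $j\le\kappa$,
$$|\varphi_t^{(j)}|\le\frac{C\,d_{\kappa+1}^{\kappa-j}}{d_1\cdots d_\kappa}\le\frac{C}{\rho(v)} ,$$
which proves (4).

Under both laws, take $U=0$ and let the errors be i.i.d. given $W$. Under $P_0$, their distribution function on $[-1,1]$ is $H^0(x)=1/2+x/4$. Under $P_1$, use $H^0$ if $w$ is not separated, and otherwise use
$$H_w^1=H^0+\frac14\sum_{t=1}^T(u_t-v_t)\varphi_t .$$
For large $K$, (4) shows that the added term and its first $s$ derivatives are at most $1/8$ in absolute value. So $H^1_w$ takes values in $[1/8,7/8]$, satisfies Assumption 2, and extends to a distribution function on $\mathbb R$.

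At a separated $w$, we have $H_w^1(v_t)=H^0(u_t)$ for every $t$, so the conditional laws of $Y$ coincide. At any other $w$, both are products of Bernoulli laws whose parameters lie in $[1/4,3/4]$ and differ by at most $L\delta/4$. Their Hellinger distance is at most $C\delta$. Enlarging $K$ if necessary proves (a).

*Part (b).* Under $P_0$, let $U$ have law $G$, independently of $W$. Under $P_1$, keep $G$ at covariate values that are not separated. At those values, all outcome probabilities are bounded below by a positive constant and are Lipschitz in the indices. The Hellinger distance is therefore at most $C\delta$.

Now let $w$ be separated, and write $z(\alpha)=z(\alpha;v)$. Let $\tilde z(\alpha)$ be the vector of divided differences, at the same nodes $v$, of the values $F(\alpha+u_1),\dots,F(\alpha+u_T)$. Then
$$\tilde z_j(\alpha)-z_j(\alpha)=\sum_{t\le j}\frac{F(\alpha+u_t)-F(\alpha+v_t)}{\prod_{r\le j,\ r\ne t}(v_t-v_r)} .$$
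All gaps are at most 2 and $\kappa=T-1$, so each denominator is at least $2^{-T}\rho(v)$ in absolute value. Hence
$$\sup_\alpha\|\tilde z(\alpha)-z(\alpha)\|\le C\delta/\rho(v)\le C/K .$$
Define
$$\lambda=\Gamma(v)^{-1}\int\{e(\tilde z)-e(z)\}\,dG,\qquad dG_w(\alpha)=\{1+\lambda^\top e(z(\alpha))\}\,dG(\alpha).$$
By (3) and the boundedness of $z$, we have $|\lambda^\top e(z)|\le C/K\le1/2$ for large $K$. By construction,
$$\int e(z)\,dG_w=\int e(z)\,dG+\Gamma(v)\lambda=\int e(\tilde z)\,dG. \tag{5}$$
The constant coordinate of (5) shows that $G_w$ is a probability measure. It is measurable in $w$, and we take it as the law of $U$ given $W=w$ under $P_1$.

Newton's interpolation formula supplies linear forms $\Lambda_1,\dots,\Lambda_T$, depending only on $v$, such that
$$F(\alpha+v_t)=\Lambda_t(z(\alpha)),\qquad F(\alpha+u_t)=\Lambda_t(\tilde z(\alpha)).$$
For $y\in\{0,1\}^T$, the function $\Psi_y=\prod_t\Lambda_t^{y_t}(1-\Lambda_t)^{1-y_t}$ is a polynomial of degree at most $T$. So (5) gives
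$$P_1(Y=y\mid W=w)=\int\Psi_y(z)\,dG_w=\int\Psi_y(\tilde z)\,dG=P_0(Y=y\mid W=w).$$
This proves (b). ∎

### 7.4 Proof of Theorem 3

*Step 1: the pilot estimator.* This step is the usual cube-root argument, with uniform constants. Let
$$f_b=(Y_1-Y_2)\,\mathbb I\{I_1(b)>I_2(b)\},\qquad Q=I_1(\theta)-I_2(\theta).$$
Given $Z$, the density of $Q$ is at most $C$, and it is at least $c$ on $[-1/(2L),1/(2L)]$. Also $I_1(b)-I_2(b)=Q+D^\top(b-\theta)$. By (1) and $H_W'\ge1/L$,
$$\begin{aligned}E[f_\theta-f_b]&\ge L^{-1}E\big[|Q|\,\mathbb I\{Q\text{ lies strictly between }0\text{ and }-D^\top(b-\theta)\}\big]\\&\ge c\,E\big[\min\{|D^\top(b-\theta)|,1/(2L)\}^2\big]\ \ge\ c\|b-\theta\|^2 .\end{aligned}$$
The last step uses the boundedness of $D$ and $\Theta$, together with $E[DD^\top]\succeq I_k/L$.

We use the following maximal inequality (van der Vaart and Wellner, 1996, Theorems 2.6.7 and 2.14.1). For a suitably measurable VC-subgraph class with envelope $\bar f$, the expected supremum of $|(\mathbb P_n-P)f|$ is at most $C(P\bar f^2/n)^{1/2}$, where $C$ depends only on the VC index.

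The class $\{f_b-f_\theta:\|b-\theta\|\le r\}$ has VC index bounded in terms of $k$, and it has envelope $\mathbb I(|Q|\le2Lr)$. The expected supremum is thus at most $C(r/n)^{1/2}$. Applying Markov's inequality on the shells $2^j\epsilon<\|b-\theta\|\le2^{j+1}\epsilon$ gives
$$P(\|\tilde\theta-\theta\|>\epsilon)\le C\sum_{j\ge0}\frac{(2^j\epsilon/n)^{1/2}}{(2^j\epsilon)^2}\le C(n\epsilon^3)^{-1/2}. \tag{6}$$
This proves the first claim.

Now let $\kappa\ge2$, so that $\eta\le1/8$, and let $n$ be large. Put $\Delta=\theta-\tilde\theta$. By (6), the event $\|\Delta\|\le\tau^{1-\eta/2}$ has probability tending to one uniformly. We condition on the first half of the sample and work on this event. Write $v_t=I_t(\tilde\theta)$.

*Step 2: the selected units.* On the event (2), we have $g_t\le\tau^\eta g_{t+1}$ for $3\le t\le\kappa$. Moreover,
$$g_2\le\tau^{1-\kappa(\kappa-1)\eta}\le\tau^{(2\kappa-1)\eta}\le\tau^\eta g_3 ,$$
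because $(\kappa^2+\kappa-1)\eta\le1$. It follows from Definition 1 that
$$\ell_2=1+O(\tau^\eta),\qquad \ell_t=O(\tau^\eta)\ \ (t\ge3),\qquad R=Y_1-Y_2+O(\tau^\eta). \tag{7}$$
Integrating first over $g_2$, the Lebesgue measure of the region (2) is
$$V=\tau\{\eta\log(1/\tau)\}^{\kappa-1}.$$
Assumption 3, applied at $b=\tilde\theta$, gives
$$cV\le E[\omega\mid Z]\le CV. \tag{8}$$
For the lower bound, restrict $v_1$ to the left half of $J$ and the unused indices to $J$, and note that all selected gaps are at most $\tau^\eta\le1/(2L)$.

Let $n_2$ be the size of the second half, and define
$$N=n_2V\asymp n^{2/3}(\log n)^{\kappa-1-a},\qquad M=V^{-1}E[\omega H_W'(v_1)DD^\top].$$
By (8) and Assumptions 2 and 3, the eigenvalues of $M$ lie in $[c,C]$.

*Step 3: conditional means.* Since $|H_W''|\le L$, on the event (2) we have
$$H_W(I_t(\theta))-H_W(v_t)=H_W'(v_1)Z_t^\top\Delta+O(\tau^\eta\|\Delta\|),\qquad t\le\kappa+1 .$$
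Here $\tau^\eta\|\Delta\|\le\tau$. Combining this with Theorem 1, (7) and $g_2\cdots g_{\kappa+1}\le\tau$ gives
$$E[R\mid W]=H_W'(v_1)D^\top\Delta+O(\tau). \tag{9}$$
Since $\tau^{2\eta}\le g_{\kappa+1}\le\tau^\eta$, we also have $|S|\le\tau^{-2\eta}$ and
$$E[S\mid W]=H_W'(v_1)+O(\tau^\eta+\tau^{-2\eta}\|\Delta\|)=H_W'(v_1)+O(\tau^\eta). \tag{10}$$

*Step 4: linearization.* Let $\hat M=\hat B/N$. By (8), (10) and Chebyshev's inequality,
$$\hat M-M=O_P(\tau^\eta+\tau^{-2\eta}N^{-1/2})=O_P(\tau^\eta).$$
The last equality holds because $N^{-1/2}$ and $\tau$ differ only by a power of $\log n$, and $3\eta<1$. In particular, $\hat M$ is invertible with probability tending to one.

Define
$$\zeta=N^{-1}\sum_i\{\omega_iR_iD_i-E[\omega RD]\}.$$
By (7) and (8), $E\|\zeta\|^2\le C/N$. By (8) and (9),
$$N^{-1}\sum_i\omega_iR_iD_i=M\Delta+\zeta+O(\tau).$$
Therefore
$$\hat\theta-\theta=\hat M^{-1}\{\zeta+(M-\hat M)\Delta+O(\tau)\}=M^{-1}\zeta+O_P(\tau), \tag{11}$$
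where we used $\tau^\eta\|\Delta\|\le\tau$ and $\tau^\eta N^{-1/2}=O(\tau)$.

Finally,
$$\tau\sqrt N\asymp(\log n)^{(\kappa-1-3a)/2}=O(1). \tag{12}$$
Hence $\hat\theta-\theta=O_P(N^{-1/2})$, which is the stated rate. All constants are uniform over $\mathcal P(s,L)$. ∎

### 7.5 Proof of Theorem 4

We keep the notation and the conditioning of Section 7.4. Since $a>(\kappa-1)/3$, (11) and (12) give
$$\sqrt N(\hat\theta-\theta)=M^{-1}\sqrt N\zeta+o_P(1).$$
Let $\Omega=V^{-1}E[\omega R^2DD^\top]$. By (7), on the event (2),
$$E[R^2\mid W]=P(Y_1\ne Y_2\mid W)+O(\tau^\eta)\ge\frac1{2L}.$$
Together with (8), this shows that the eigenvalues of $\Omega$ lie in $[c,C]$.

The vector $\sqrt N\zeta$ is a sum of independent centered terms, each bounded by $CN^{-1/2}$. Its covariance matrix is $\Omega+O(V)$. The Lindeberg theorem gives $\Omega^{-1/2}\sqrt N\zeta\to N(0,I_k)$.

By Chebyshev's inequality, $N^{-1}\sum_i\omega_iR_i^2D_iD_i^\top=\Omega+O_P(N^{-1/2})$. Hence
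$$N\hat\Sigma=M^{-1}\Omega M^{-1}+o_P(1).$$
Along any subsequence on which $M$ and $\Omega$ converge, Slutsky's lemma gives the normal limit. Every subsequence has a further subsequence of this kind. The argument applies to every sequence of pilot values with $\|\Delta\|\le\tau^{1-\eta/2}$, so the limit also holds unconditionally.

Finally, $\|\hat\Sigma\|^{1/2}=O_P(N^{-1/2})=o_P(n^{-1/3})$, because $a<\kappa-1$. ∎

### 7.6 Proof of Theorem 5

The upper bounds follow from Theorem 3, with $a=(\kappa-1)/3$ when $\kappa\ge2$. For part (b), we use $\mathcal P(F,G)\subset\mathcal P(T,L')$.

For the lower bounds, take $\kappa=T-1$ in part (b). For $0<\epsilon<1$, the set $\{x\in[0,1]^\kappa:x_1\cdots x_\kappa\le\epsilon\}$ has volume
$$\epsilon\sum_{j=0}^{\kappa-1}\frac{\log^j(1/\epsilon)}{j!}.$$
For fixed $t$ and $\mathcal S$, the gaps $(I_r(b)-I_t(b))_{r\in\mathcal S}$ have a bounded density on $[-2,2]^\kappa$. A union bound over $(t,\mathcal S)$ gives, for all $b\in\Theta$ and $\epsilon\le1/2$,
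$$P\{\rho(I(b))<\epsilon\}\le C\epsilon\log^{\kappa-1}(1/\epsilon). \tag{13}$$

Let $r_n=\{n(\log n)^{\kappa-1}\}^{-1/3}$. Fix an interior point $\theta_0$ of $\Theta$, and choose $\theta_1\in\Theta$ at distance $\delta=c_0r_n$ from it. Let $P_0$ and $P_1$ be the laws from Theorem 2. They have the same covariate distribution, so by (13),
$$d^2(P_0,P_1)\le K^2\delta^2\,P\{\rho(I(\theta_1))<K\delta\}\le C\delta^3\log^{\kappa-1}(1/\delta).$$
For all large $n$, it follows that
$$d^2(P_0^n,P_1^n)\le n\,d^2(P_0,P_1)\le Cc_0^3 .$$
Choose $c_0$ so that the right side is at most $1/9$. The total variation distance between $P_0^n$ and $P_1^n$ is then at most $1/3$.

For any estimator, the events $\{\|\hat\theta-\theta_0\|<\delta/2\}$ and $\{\|\hat\theta-\theta_1\|<\delta/2\}$ are disjoint. Therefore
$$\max_{j=0,1}P_j^n\big(\|\hat\theta-\theta_j\|\ge c_0r_n/2\big)\ge\frac{1-1/3}{2}=\frac13 .$$
This proves both lower bounds. ∎
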